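\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath}
\title{\textbf{$2$-connected $3$-Sasakian $7$-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\RP}{\mathbb{RP}}
\begin{document}
\maketitle

\begin{abstract}
We study compact $7$-dimensional $3$-Sasakian, or more generally
$3$-quasi-Sasakian, manifolds with $H_1=H_2=0$ whose canonical foliation
has generic leaf $S^3$. Neither regularity nor symmetry is assumed. We
prove that such a manifold is homothetic to one of the manifolds $P_k$ of
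Grove, Wilking and Ziller, unless it belongs to one explicitly described
exceptional type, for which $H^4$ is not cyclic. Thus, when $H^4$ is
cyclic, its order determines the metric up to scale. In particular, no
exotic $7$-sphere carries a $3$-Sasakian structure with generic leaf $S^3$,
or one whose leaves are all lens spaces.
\end{abstract}

\section{Introduction}

Cappelletti Montano, De Nicola and Dileo showed in \cite{cdd1} that the
Reeb vector fields of a $3$-quasi-Sasakian manifold span a Riemannian
foliation, whose leaves are modelled on an abelian group or on $Sp(1)$, and
they sorted these manifolds by rank. In \cite{cdd2} they proved that the
abelian case is $3$-cosymplectic and that the case of maximal rank is
$3$-Sasakian up to homothety. The global classification thus leads to the
problem of classifying compact $3$-Sasakian manifolds, which is open even
in dimension $7$.

The \emph{regular} case is understood. In dimension $7$ it was settled by
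Friedrich and Kath \cite{fk}, using the theorem of Hitchin \cite{hit1} and
Friedrich--Kurke \cite{fku}. In higher dimensions it is equivalent to the
LeBrun--Salamon conjecture, of which proofs have recently been given in
\cite{oai,hlw}. Non-regular manifolds are far more numerous. Boyer,
Galicki, Mann and Rees \cite{bgmr} constructed $7$-dimensional examples
with arbitrary second Betti number. Later Grove, Wilking and Ziller
\cite{gwz} found the first $2$-connected ones other than $S^7$. These are
the manifolds $P_k$, with $H^4(P_k;\Z)=\Z_k$, which fibre over self-dual
Einstein orbifolds constructed by Hitchin \cite{hit2}.

The classification results known to us in the non-regular case assume
continuous symmetries. Calderbank and Singer \cite{cs} classified the toric
orbifolds, and Broder \cite{broder} characterized Hitchin's metrics among
the $SO(3)$-invariant Einstein metrics on the same orbifolds. Without
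symmetry, Lock and Viaclovsky \cite{lv} showed that Hitchin's metrics are
rigid under deformation. Moreover, while every homotopy $7$-sphere is
Sasaki--Einstein \cite{bgk}, it is not known whether an exotic one can be
$3$-Sasakian.

In this paper we obtain a classification from topological assumptions
alone. The generic leaf of a compact $3$-Sasakian manifold is either $S^3$
or $SO(3)$. We prove that \emph{a compact $3$-Sasakian $7$-manifold with
generic leaf $S^3$, with $H_1=H_2=0$ and with $H^4$ cyclic of order $k$ is
isometric to $P_k$}. If $H^4$ is not cyclic, we show that a single further
configuration of singular leaves is possible (Theorem \ref{main}).

The plan is that of Hitchin's proof in the regular case: the Riemann--Roch
theorem on the twistor space produces Killing fields, and these identify
the metric. The new difficulty is that nothing is known in advance about
the singular leaves. We first use equivariant cohomology to show that they
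form a union of real projective planes and of isolated points. Three
Riemann--Roch identities and one inequality then leave only one projective
plane. Finally we recover the cone over the manifold as an orbit closure of
the kind studied in \cite{bbfjls}.

Two questions are not settled here. We do not decide whether the
exceptional configuration occurs. Also, the classification does not cover
manifolds with generic leaf $SO(3)$, so the problem of exotic $7$-spheres
is solved only under the assumptions of Corollary \ref{spheres}.

\section{Preliminaries}

All manifolds are connected. Homology and cohomology have integer
coefficients unless otherwise stated. For $3$-quasi-Sasakian structures
$(\phi_\alpha,\xi_\alpha,\eta_\alpha,g)$, their fundamental forms
$\Phi_\alpha$ and their rank we follow \cite{cdd1}. We begin by reducing to
the $3$-Sasakian case.

\begin{lemma}\label{reduction}
A compact $3$-quasi-Sasakian $7$-manifold with $b_1=b_2=0$ is homothetic
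to a $3$-Sasakian manifold, with the same canonical foliation.
\end{lemma}
\begin{proof}
By \cite{cdd1}, $[\xi_\alpha,\xi_\beta]=c\xi_\gamma$ with $c$ constant, and
the rank is $3$ or $7$ if $c\ne0$. If $c=0$, the manifold is
$3$-cosymplectic \cite{cdd2}. Then $\eta_1\wedge\Phi_1^3$ is a volume form
with closed factors, so $b_1>0$. If the rank is $3$, each $d\eta_\alpha$ is
a non-zero constant multiple of $\eta_\beta\wedge\eta_\gamma$. Hence
$\eta_1\wedge\eta_2\wedge\eta_3$ and the horizontal part $\omega_1$ of
$\Phi_1$ are closed. As $\omega_1^2\wedge\eta_1\wedge\eta_2\wedge\eta_3$ is
a volume form, $b_2>0$. So the rank is maximal, and the claim follows from
\cite{cdd2}.
\end{proof}

From now on $S$ is a compact $3$-Sasakian $7$-manifold. We recall some
facts from \cite[Chapter 13]{bg}. The leaves are the orbits of a locally
free action of $G=Sp(1)$, and $M=S/G$ is a self-dual Einstein orbifold. The
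generic leaf is $S^3$ if the action is effective. Otherwise $-1$ acts
trivially and the generic leaf is $SO(3)$. If $\Gamma\subset G$ is the
stabilizer of a point, the complexified slice representation is
$H\otimes E$. Here $H$ is the standard representation and
$E\colon\Gamma\to SU(2)$ is a homomorphism. Also, $b_3(S)=0$ by \cite{gs}.

Assume that $G$ acts effectively, and let $U\subset G$ be the circle
generated by $\xi_1$. The twistor space $Z=S/U$ is a K\"ahler--Einstein
Fano orbifold of complex dimension $3$. We write $n(z)$ for the order of
the cyclic isotropy group at $z\in Z$. The Weyl element of $G$ induces an
antiholomorphic involution $\sigma$ of $Z$. The circle bundle $S\to Z$
defines an ample orbifold line bundle $\OO(1)$. With $L=\OO(2)$, the
contact structure is an exact sequence
\[
0\to D\to TZ\to L\to0,\qquad \Lambda^2D=L,\qquad K_Z=\OO(-4).
\]
The cone over $S$, with its vertex added, is the normal affine variety
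$X=\operatorname{Spec}R$, where $R=\bigoplus_{j\geq 0} R_j$ and
$R_j=H^0(Z,\OO(j))$. Away from the vertex it has a holomorphic symplectic
form of weight $2$. We put
\[
h=\dim R_2,\qquad
v=\int_Zc_1(\OO(1))^3=\frac{\operatorname{vol}(S)}{\operatorname{vol}(S^7)},
\]
so that $\sum_j\dim R_j\,t^j\sim v(1-t)^{-4}$ as $t\to1$. The next lemma
collects known results.

\begin{lemma}\label{known}
Suppose that $G$ acts effectively and that $S$ does not have constant
curvature. Then:
\begin{description}
\item[(i)] $H^i(Z,\OO(j))=0$ for $i>0$ and $j\ge-3$, and $R_1=0$;
\item[(ii)] $R_2$ is a reductive Lie algebra under the Poisson bracket, and
$\chi(Z,TZ)\le h$;
\item[(iii)] $v\le1/|\Gamma|$ for every stabilizer $\Gamma$;
\item[(iv)] the graded ring $R$ determines $S$ up to isometry.
\end{description}
\end{lemma}
\begin{proof}
(i) The first claim is the Kodaira--Baily vanishing theorem. An element of
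$R_1$ restricts to an eigenfunction on $S$ with eigenvalue $7$, so it
vanishes by Obata's theorem.

(ii) By Matsushima's theorem, $H^0(TZ)$ is the complexification of the
algebra of holomorphic Killing fields of $Z$. These lift to Killing fields
of $S$ commuting with $\xi_1$. By Tanno's theorem \cite{tanno}, the lifts
preserve the whole $3$-Sasakian structure, up to multiples of $\xi_1$. So
every holomorphic vector field is contact, and $H^0(TZ)\cong R_2$ is
reductive. Akizuki--Nakano vanishing for $TZ=\Omega^2\otimes K_Z^{-1}$
gives $H^2(TZ)=H^3(TZ)=0$.

(iii) This is Bishop's inequality for the orbifold $M$ \cite{borz}.

(iv) This is the uniqueness, up to automorphisms, of a Sasaki--Einstein
metric with given cone and Reeb field \cite{ns}.
\end{proof}

\begin{example*}\end{example*}
```

Correction: the line `\begin{example*}\end{example*}` at the end of the block above is stray. Delete it and continue the file with the following.

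```latex
We shall compare $S$ with the following examples \cite[Theorems B and
C]{gwz}. For each $k\ge1$ there is a $2$-connected $3$-Sasakian manifold
$P_k$ with $H^4(P_k)=\Z_k$, on which $G$ acts effectively as a normal
subgroup of $SO(4)$. The quotient $P_k/G$ is Hitchin's orbifold: a
$4$-sphere with cone angle $2\pi/(2k-1)$ along a smooth $\RP^2$. The
manifold $P_1$ is the round sphere.

\begin{definition}
We call $S$ \emph{admissible} if $H_1(S)=H_2(S)=0$, the generic leaf is
$S^3$, and $S$ is not the round sphere.
\end{definition}

An admissible manifold does not have constant curvature. Indeed, a
non-trivial perfect group acting freely and linearly on $S^7$ has even
order, since otherwise its Sylow subgroups are cyclic and it is solvable.
It therefore contains $-\mathrm{Id}$, and then $-1\in G$ acts trivially on
the quotient. So Lemma \ref{known} applies. \emph{Until Theorem \ref{main},
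$S$ is admissible.}

\section{The singular leaves of the canonical foliation}

In this section we determine the possible stabilizers and the shape of the
singular set of $M$. We write $\mathbf T^*$ and $\mathbf I^*$ for the
binary tetrahedral and icosahedral groups.

\begin{lemma}\label{equivariant}
We have $H^j_G(S)=0$ unless $4\mid j$. If $H^4(S)$ is cyclic, then
$H^8_G(S)$ is generated by two elements. Moreover, $M$ is a rational
homology $4$-sphere.
\end{lemma}
\begin{proof}
The cohomology of $S$ lies in degrees $0,4,7$, and that of $BG$ in degrees
divisible by $4$. In the Borel spectral sequence the terms $E_\infty^{p,7}$
are subgroups of $\Z$. They have rank zero, because
$H^*_G(S;\mathbb Q)=H^*(M;\mathbb Q)$ vanishes above degree $4$. Only the
rows $0$ and $4$ remain, and the claims follow.
\end{proof}

In particular, $Z$ has the Betti numbers of $\C\mathbb P^3$.

\begin{lemma}\label{sigma}
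If $-1$ stabilizes a point, then the stabilizer is $\mathbf T^*$ or
$\mathbf I^*$, and $E(-1)=1$. Such points form finitely many leaves, and at
most two if $H^4(S)$ is cyclic.
\end{lemma}
\begin{proof}
We have $E(-1)=\pm1$. If $E(-1)=-1$, then $-1$ acts trivially on the
tangent space, hence on $S$, which is excluded. So $-1$ acts on the slice
as $-\mathrm{Id}$, and its fixed set is a finite union of orbits
$G/\Gamma_a$. All other stabilizers have odd order. Since $\dim M=4$,
restriction gives
\[
H^j_G(S;\Z_{(2)})\cong\bigoplus_aH^j(\Gamma_a;\Z_{(2)}),\qquad j\ge5 .
\]
Now $H^6(\Gamma_a)\cong\operatorname{Hom}(\Gamma_a,\C^*)$, so the
abelianization of $\Gamma_a$ has odd order by Lemma \ref{equivariant}.
Among the subgroups of $G$ of even order, this leaves $\mathbf T^*$ and
$\mathbf I^*$. The last claim follows from
$H^8(\Gamma_a;\Z_{(2)})=\Z_8$.
\end{proof}

\begin{lemma}\label{components}
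Let $q>1$ be a power of an odd prime $p$. Every connected component of
$Z_q=\{z: q\mid n(z)\}$ is $\sigma$-invariant, and is a point or a rational
curve.
\end{lemma}
\begin{proof}
The set $Z_q=S^{\Z_q}/U$ is a smooth complex suborbifold. Its components
have dimension at most one, because $\Z_q$ acts non-trivially on $L$ and on
$\Lambda^2D$. With Lemma \ref{sigma}, this shows that $\{n(z)>1\}$ has real
dimension at most $2$.

Let $\mathcal F$ be the quotient of the constant sheaf $\Z$, on the
underlying space of $Z$, with stalks $\Z/n(z)$. Consider the Leray spectral
sequence of $\rho\colon S\times_UEU\to Z$. The odd direct images vanish.
For $i>0$ we have $R^{2i}\rho_*\Z\cong\mathcal F$, generated by $x^i$,
where $x$ generates $H^2(BU)$. Since $H^a(\mathcal F)=0$ for $a\ge3$, the
map $H^8_U(S)\to H^0(\mathcal F)$ is onto, and $H^1(\mathcal F)$ is a
subquotient of $H^9_U(S)$. By Leray--Hirsch,
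$H^*_U(S)=H^*_G(S)\oplus xH^*_G(S)$. Hence $H^9_U(S)=0$, and
$H^8_U(S)=H^8_G(S)$ is fixed by $\sigma$. As $x^4$ is also fixed, we
conclude that $H^1(\mathcal F)=0$ and that $\sigma$ acts trivially on
$H^0(\mathcal F)$.

Let $K$ be a component of $Z_q$. The $p$-primary part $\mathcal F_p$ has a
section equal to $q/p$ on $K$ and to zero elsewhere. Its support is exactly
$K$, so $\sigma K=K$. If $K$ is a curve, it is also a component of $Z_p$,
so $H^1(K,\mathcal F_p)$ is a direct summand of $H^1(\mathcal F)=0$. On $K$
the sheaf $\mathcal F_p$ maps onto a non-zero constant sheaf, with finitely
supported kernel. Therefore $K$ has genus zero.
\end{proof}

\begin{theorem}\label{local}
Every singular point of $M$ is of one of the following types:
\begin{description}
\item[(a)] an \emph{edge point}: $\Gamma=\Z_m$, with $m\ge3$ odd, fixes one
plane and rotates the orthogonal plane;
\item[(b)] a \emph{crossing}: $\Gamma=\Z_m\times\Z_{m'}$, with $m,m'\ge3$
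odd and coprime, and the factors rotate two orthogonal planes;
\item[(c)] a \emph{cusp}: $\Gamma=\mathbf T^*$ and $E$ has image $\Z_3$;
\item[(d)] an \emph{icosahedral point}: $\Gamma=\mathbf I^*$ and $E$ is
trivial.
\end{description}
The icosahedral points are isolated. The rest of the singular set is a
union of topologically embedded projective planes
$\Sigma_1,\dots,\Sigma_r$, where $\Sigma_i$ has generic stabilizer
$\Z_{m_i}$. They meet only at the crossings, transversally. Each cusp lies
on exactly one $\Sigma_i$, and then $m_i=3$.
\end{theorem}
\begin{proof}
A point $z\in Z$ is fixed by $\sigma$ if and only if the stabilizer of a
point over $z$ meets $N(U)\setminus U$. All elements of $N(U)\setminus U$
have order $4$.

If $\Gamma$ has odd order $n$, we may assume $\Gamma=\Z_n\subset U$. Let
$\pm e$ be the weights of $E$. By Lemma \ref{components}, for each prime
power $q$ dividing $n$ the corresponding point of $Z$ is not isolated in
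$Z_q$. So $\Z_q$ fixes a vector of the slice, that is, $e\equiv\pm1$ modulo
$q$. Grouping the maximal prime powers by this sign gives (a) or (b).

Otherwise Lemma \ref{sigma} applies, and $E$ factors through $A_4$ or
$A_5$. For $A_5$ it is trivial. For $A_4$ its image is trivial or $\Z_3$.
In the first case $Z_3$ would have an isolated point, which is not fixed by
$\sigma$ because no element of $\mathbf T^*$ inverts an element of order
$3$. This is impossible, so we have (c). Here the slice is the complex
reflection representation $H\otimes\varpi$ of $\mathbf T^*$, with $\varpi$
a character of order $3$. Its four mirrors are permuted transitively, and
each is preserved by a subgroup $\Z_6$.

Let $C_1,\dots,C_r$ be the curves in $Z$ whose generic isotropy has odd
order $m_i>1$. They are rational and $\sigma$-invariant by Lemma
\ref{components}. By the above, $\sigma$ has no fixed point on them. Each
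$C_i$ meets a twistor line in at most two points, which are exchanged by
$\sigma$. Hence its image in $M$ is $\Sigma_i=C_i/\sigma\cong\RP^2$.
\end{proof}

\section{Riemann--Roch identities on the twistor space}

We now relate the singular set to $v$ and $h$. Let $N_1$, $N_2$, $N_3$ be
the numbers of crossings, cusps and icosahedral points. Let $n_{ij}$, for
$i\ne j$, be the number of points of $\Sigma_i\cap\Sigma_j$, and put
$\beta_i=1/m_i$.

Degrees on $C_i$ will be orbifold degrees, computed after discarding the
generic isotropy group. Since $\Z_{m_i}$ acts non-trivially on $L$, we have
$TC_i\subset D$. Put
\[
d_i=\deg L|_{C_i}>0,\qquad \kappa_i=\deg TC_i,\qquad
\nu_i=\deg(D/TC_i),\qquad\varepsilon_i=\tfrac12m_i\nu_i .
\]
A crossing with $\Sigma_j$ gives two orbifold points of order $m_j$ on
$C_i$, and a cusp gives two of order $2$. Therefore
\begin{equation}\label{degrees}
\kappa_i=2-2\sum_jn_{ij}(1-\beta_j)-\#\{\mbox{cusps on }\Sigma_i\},\qquad
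d_i=\kappa_i+2\beta_i\varepsilon_i .
\end{equation}

Let $\chi_{n-1}$ be the polynomial with
$\chi_{n-1}(2\cos\psi)=\sin n\psi/\sin\psi$. We define a linear functional
$\lambda$ on $\C[t]$ by $\lambda(\chi_{n-1})=\chi(Z,\OO(n-2))$ for $n\ge1$.
By Lemma \ref{known}, its values on $\chi_0,\chi_1,\chi_2,\chi_3$ are
$0,1,0,h$.

\begin{lemma}\label{RR}
There is a constant $A$ such that, for every polynomial $f$,
\[
\lambda(f)=vf'(2)+Af(2)+\sum_{i=1}^rc_i(f)+\sum_yp_y(f).
\]
Here $y$ runs over the crossings, cusps and icosahedral points, and
\begin{gather*}
c_i(f)=\frac1{4m_i}\sum_{l=1}^{m_i-1}
\Big(d_if'(t_l)+\nu_i\frac{t_lf(t_l)}{4-t_l^2}\Big),\qquad
t_l=2\cos\frac{2\pi l}{m_i},\\
p_y(f)=\frac1{|\Gamma_y|}\sum_{\gamma\in\Gamma_y,\ t(\gamma)\ne s(\gamma)}
\frac{f(t(\gamma))}{t(\gamma)-s(\gamma)},
\end{gather*}
where $t(\gamma)$ and $s(\gamma)$ are the traces of $\gamma$ on $H$ and on
$E$.
\end{lemma}
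\begin{proof}
We apply Kawasaki's theorem \cite{kaw} to $\OO(n-2)$, that is, we take
$f=\chi_{n-1}$. As $K_Z=\OO(-4)$, the identity element contributes
$\int_Ze^{nc_1(\OO(1))}\hat A(Z)$, which is $vn^3/6$ plus a multiple of
$n$. This gives the first two terms, since $f(2)=n$ and $f'(2)=(n^3-n)/6$.

Next let $\zeta=e^{\sqrt{-1}\psi}\ne1$ be an $m$-th root of unity, where
$m=m_i$ and we drop the index $i$. It acts by $\zeta$ on $\OO(1)|_C$ and by
$\zeta^{-2}$ on the conormal bundle. The normal bundle has degree $d+\nu$.
The contribution of $\zeta$ is therefore
\[
\frac{\zeta^{n-2}}{m(1-\zeta^{-2})^2}
\Big(\frac{(n-2)d}2+\frac\kappa2-\frac{d+\nu}{\zeta^2-1}\Big).
\]
Its real part is
$\big((d+\nu)\cot\psi\sin n\psi-nd\cos n\psi\big)/(8m\sin^2\psi)$. This is
the summand of $c_i(f)$, because
\begin{equation}\label{derivative}
\chi_{n-1}'(2\cos\psi)=\frac{\cot\psi\sin n\psi-n\cos n\psi}{2\sin^2\psi}.
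\end{equation}

The remaining contributions come from the elements $\gamma\in\Gamma_y$
which fix no non-zero vector of the slice. These are the elements with
$t\ne s$. If $\gamma\ne-1$, it fixes two points of the twistor line. They
contribute $\zeta^n/((\zeta-\zeta^{-1})(t-s))$ and its conjugate, where
$t=\zeta+\zeta^{-1}$, and the sum is $f(t)/(t-s)$. If $\gamma=-1$, it fixes
the whole line, whose normal bundle is $\OO(1)\oplus\OO(1)$. It contributes
$(-1)^nn/4$, which is again $f(t)/(t-s)$. Each of these terms is divided by
$|\Gamma_y|$.
\end{proof}

\begin{theorem}\label{identities}
The following relations hold:
\begin{gather}
\sum_i(2+\varepsilon_i)=4+2N_1+\tfrac12N_2-2N_3,\label{euler}\\
h=2+r-2N_1-N_2-3N_3,\label{killing}\\
\begin{split}
v=1&-\frac14\sum_i(1-\beta_i)\big(\kappa_i+(1+\beta_i)\varepsilon_i\big)\\
&-\frac12\sum_{i<j}n_{ij}(1-\beta_i)(1-\beta_j)
-\frac{N_2}8-\frac{119N_3}{120}.
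\end{split}\label{volume}
\end{gather}
\end{theorem}
\begin{proof}
We apply Lemma \ref{RR} to $t-2=\chi_1-2$, to $(t-2)^2=\chi_2-4\chi_1+5$
and to $(t-2)^2(t+2)=\chi_3-2\chi_2-2\chi_1+6$. The values are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccc}
f&t-2&(t-2)^2&(t-2)^2(t+2)\\ \hline
\lambda(f)&1&-4&h-2\\
vf'(2)+Af(2)&v&0&0\\
\mbox{curve}&\frac14(1-\beta)(\kappa+(1+\beta)\varepsilon)
 &-\kappa-\varepsilon&\frac12\kappa\\
\mbox{crossing}&\frac12(1-\beta)(1-\beta')&2(\beta+\beta'-1)&-\beta-\beta'\\
\mbox{cusp}&\frac18&-\frac12&-\frac12\\
\mbox{icosahedral}&\frac{119}{120}&-2&-3
\end{array}
\]
For a curve, the three values of $tf/(4-t^2)$ are $-1+2/(t+2)$,
$4-t-8/(t+2)$ and $2t-t^2$. One sums them using, for odd $m\ge3$,
\[
\sum_lt_l=-2,\qquad\sum_lt_l^2=2m-4,\qquad
\sum_l\frac1{t_l+2}=\frac{m^2-1}4 .
\]
At a crossing, $t=2\cos(a+b)$ and $s=2\cos(a-b)$, where $a$ and $b$ run
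over the non-zero multiples of $2\pi/m$ and $2\pi/m'$ modulo $2\pi$.
Replacing $b$ by $-b$ exchanges $t$ and $s$. Hence
\[
p_y(f)=\frac1{2mm'}\sum_{a,b}\frac{f(t)-f(s)}{t-s},
\]
and the same sums apply. At a cusp, the pairs $(t,s)$ with $t\neq s$ are
$(-2,2)$, $(0,2)$ and $(1,-1)$, occurring $1$, $6$ and $8$ times. At an
icosahedral point $s=2$, and $t$ and $t^2$ have averages $0$ and $1$ over
the group.

The first column is \eqref{volume}. By \eqref{degrees},
\[
\sum_i\kappa_i=2r-N_2-2\sum_{i<j}n_{ij}(2-\beta_i-\beta_j),
\]
so the other two columns give \eqref{euler} and \eqref{killing}.
\end{proof}

\begin{lemma}\label{inequality}
We have $3r\le3+4N_1$.
\end{lemma}
\begin{proof}
Since $D=D^*\otimes L$, in the Grothendieck group of $Z$ we have
\[
\sum_p(-1)^p\,\Omega^p\otimes L=(L-1)(1-D^*+L^{-1})
=2L-TZ+\Omega^1-2L^{-1}.
\]
Let $e$ be the holomorphic Euler characteristic of this class. We have
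$\chi(\Omega^1)=-1$, because $Z$ has the Betti numbers of $\C\mathbb P^3$.
So Lemma \ref{known} gives $e=2h-\chi(TZ)-1\ge h-1$.

On the other hand, in Kawasaki's formula for the left-hand side, a fixed
component of $\zeta$ contributes $\zeta^2$ times its orbifold Euler number.
The average of $\zeta^2$ over $\Z_{n(z)}$ is $1$ if $n(z)\le2$, and $0$
otherwise. Hence $e$ is the topological Euler characteristic of
$\{n(z)\le2\}$. The complement of this set consists of the curves $C_i$, of
one further point over each cusp, and of three points over each icosahedral
point. Thus
\[
e=4-(2r-2N_1)-N_2-3N_3 .
\]
Substituting this and \eqref{killing} in $h\le e+1$ proves the lemma.
\end{proof}

\section{The singular set of the space of leaves}

We now solve these relations. One more topological fact is needed. It is
the Whitney--Massey theorem \cite{massey}, whose proof applies in a
homology sphere.

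\begin{lemma}\label{whitney}
Suppose $N_3=0$. Then all $n_{ij}$ are even, and $\varepsilon_i=\pm2$
whenever $\Sigma_i$ has no cusp.
\end{lemma}
\begin{proof}
All the local groups are complex reflection groups. So the underlying space
$|M|$ is a closed oriented PL $4$-manifold, and it can be smoothed together
with any given $\Sigma_i$ without cusps. Since $\pi_1(S)\to\pi_1(|M|)$ is
onto, $H_1(|M|)=0$. By Lemma \ref{equivariant}, $|M|$ is then an integral
homology sphere. Hence intersection numbers modulo $2$ vanish, and $n_{ij}$
is even.

If $\Sigma_i$ has no cusp, then $C_i\to\Sigma_i$ is its orientation cover.
The normal bundle of $\Sigma_i$ in $|M|$ pulls back to
$(D/TC_i)^{\otimes m_i}$. So, up to the choice of orientation,
$\varepsilon_i$ is the normal Euler number of $\Sigma_i$. The double cover
of $|M|$ branched along $\Sigma_i$ has Euler characteristic $3$, and
$b_1=0$ by the Smith sequence. Its signature is therefore $\pm1$. By the
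$G$-signature theorem this signature is $\pm\varepsilon_i/2$.
\end{proof}

\begin{theorem}\label{config}
The singular set of $M$ is a single projective plane $\Sigma$, with generic
stabilizer $\Z_m$. Moreover, one of the following holds:
\begin{description}
\item[(A)] $\Sigma$ has no cusp, $h=3$, $\kappa=2$, $\nu=4/m$ and
$v=(m+1)/(2m^2)$;
\item[(B)] $\Sigma$ has exactly three cusps, $m=3$, $h=0$ and $v=1/72$.
\end{description}
\end{theorem}
\begin{proof}
We first show that $N_1=0$. Suppose not. From $h\ge0$, \eqref{killing} and
Lemma \ref{inequality} we obtain
\[
2N_1+N_2+3N_3\le2+r\le3+\tfrac43N_1 .
\]
Hence $N_3=0$ and $N_1\le4$. By Lemma \ref{whitney}, $N_1$ is even. Thus
$(N_1,r,N_2)$ is one of $(4,6,0)$, $(2,2,0)$, $(2,3,0)$, $(2,3,1)$.

Let $\Sigma_i$ be a plane without cusps which meets another one. Put
$n_i=\sum_jn_{ij}$, an even positive integer. By \eqref{degrees},
$0<d_i\le2-\frac43n_i+2\beta_i\varepsilon_i$. This forces
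$\varepsilon_i=2$ and $n_i=2$. So $\Sigma_i$ meets just one $\Sigma_j$, and
$d_i=4(\beta_i+\beta_j)-2>0$. As $m_i$ and $m_j$ are odd and coprime, we
get $\{m_i,m_j\}=\{3,5\}$. We can now exclude the four cases.

In the case $(4,6,0)$, four of the planes have $\varepsilon_i=2$. The
left-hand side of \eqref{euler} is then at least $16$, while the right-hand
side is $12$.

In the case $(2,2,0)$, the two planes have $\kappa=-6/5$ and $\kappa=-2/3$,
and \eqref{volume} gives
\[
v=1-\frac{11}{45}-\frac{26}{75}-\frac8{15}=-\frac{28}{225}<0 .
\]

In the case $(2,3,0)$, the third plane has $\varepsilon=-2$ by
\eqref{euler}. It adds $\beta(1-\beta)/2\le25/225$ to the previous value,
so again $v<0$.

In the case $(2,3,1)$, let $\Sigma_1$ contain the cusp, so that $m_1=3$.
Here $\sum_i(2+\varepsilon_i)=17/2$. If $\Sigma_1$ meets no other plane,
then $\varepsilon_2=\varepsilon_3=2$. This gives $\varepsilon_1=-3/2$,
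$\kappa_1=1$ and $d_1=0$. Otherwise $\Sigma_1$ meets a plane with $m=5$ and
$\varepsilon=2$. This gives $\varepsilon_1\le5/2$, $\kappa_1=-11/5$ and
$d_1\le-11/5+5/3<0$. Both contradict $d_1>0$.

Therefore $N_1=0$, and $r\le1$ by Lemma \ref{inequality}. If $r=0$, then
$N_2=0$, so $N_3=2$ by \eqref{euler} and $h=-4$, which is absurd. So $r=1$
and $h=3-N_2-3N_3$. If $N_3=1$, then $N_2=0$, $\varepsilon=0$ and
$\kappa=2$, whence $v=1-\frac12(1-\beta)-\frac{119}{120}<0$. So $N_3=0$,
$N_2\le3$, $\varepsilon=2+N_2/2$ and $\kappa=2-N_2$.

For $N_2=0$ we obtain (A). If $N_2>0$, then $m=3$ and \eqref{volume} gives
$v=(16-5N_2)/72$. By Lemma \ref{known}, $v\le1/|\mathbf T^*|=3/72$. Hence
$N_2=3$, and we obtain (B).
\end{proof}

\section{The cone and the classification theorem}

It remains to show that in case (A) the integer $m$ determines the metric.
We assume (A) in the next three lemmas, and put $\delta=m+2$, so that
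$d=2\delta/m$. We write $V_j$ for the $SL_2$-module of binary forms of
degree $j$ in $u_1,u_2$.

\begin{lemma}\label{dimension}
We have $\dim R_m=\delta+1$.
\end{lemma}
\begin{proof}
From $\lambda(1)=0$ and $\sum_lt_l/(4-t_l^2)=-(m^2-1)/12$ we find
$A=(m^2-1)/(12m^2)$. Take $f=\chi_{m+1}-\chi_1$. Then $f(2)=m$ and
$f'(2)=m(m^2+6m+11)/6$. At $t_l=2\cos\psi_l$ we have $f=0$ and, by
\eqref{derivative}, $f'=-m\cos2\psi_l/(2\sin^2\psi_l)$. Since
$\sum_l\cos2\psi_l/\sin^2\psi_l=(m-1)(m-5)/3$, Lemma \ref{RR} gives
\[
\dim R_m-1=\frac{(m+1)(m^2+6m+11)+(m^2-1)-(m+2)(m-1)(m-5)}{12m}.
\]
The right-hand side equals $m+2$.
\end{proof}

\begin{lemma}\label{modules}
The Lie algebra $R_2$ is isomorphic to $\mathfrak{sl}_2$. For the resulting
action of $SL_2$ on $X$, we have $R_m\cong V_\delta$, and $R_{m+2}$ does
not contain $V_{\delta-2}$. The Casimir function $q\in R_4$ is not zero.
\end{lemma}
\begin{proof}
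Let $F\subset X\setminus\{0\}$ be the cone over $C$. It is the fixed set of
$\Z_m$, which multiplies the symplectic form by a non-trivial character.
Hence $F$ is a smooth Lagrangian surface. The bundle $\OO(m)$ has degree
$\delta$ on $C=\C\mathbb P^1$, so $F\cong(\C^2\setminus\{0\})/\Z_\delta$,
with coordinates $z_1,z_2$ of weight $m/\delta$.

Taking Hamiltonian vector fields identifies the conormal bundle of $F$ with
$TF$ and lowers weights by $2$. So the leading term along $F$ of a
homogeneous function lies in $\C[z_1,z_2,w_1,w_2]^{\Z_\delta}$. Here
$w_i=\partial/\partial z_i$ has weight $2-m/\delta$, and the degree in $w$
is the order of vanishing along $F$. An invariant monomial of bidegree
$(a,b)$ in $(z,w)$ has $a-b=l\delta$ for some $l\in\Z$. Its weight is
$lm+2b$, which is at least $m+4$ if $l<0$. As $m\geq3$ is odd, the weights
$2$, $m$, $m+2$ occur only in the bidegrees $(1,1)$, $(\delta,0)$,
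$(\delta+1,1)$ respectively. We obtain linear injections
\[
R_2\to\mathfrak{gl}_2,\qquad R_m\to V_\delta,\qquad
R_{m+2}\to V_{\delta+1}\otimes V_1=V_{\delta+2}\oplus V_\delta .
\]
The first sends a function to the restriction to $F$ of its Hamiltonian
field, so it respects brackets. Its image is reductive of dimension $3$,
hence it is $\mathfrak{sl}_2$. The other two are then equivariant, and the
second is onto by Lemma \ref{dimension}. Finally, the leading term of $q$
is a non-zero multiple of $(z_1w_1+z_2w_2)^2$.
\end{proof}

Let $SL_2\times\C^*$ act on $V_2\oplus V_\delta$, the second factor having
weights $2$ and $m$. Let $X_m$ be the closure of the orbit of
$(u_1u_2,\ u_1^\delta+u_2^\delta)$. This model is suggested by
\cite[\S\S2--3]{bbfjls}, where such orbit closures are used to describe
isolated symplectic singularities.

\begin{lemma}\label{cone}
The cone $X$ is $\C^*$-equivariantly isomorphic to the normalization of
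$X_m$.
\end{lemma}
\begin{proof}
By Lemma \ref{modules}, $R_2$ and $R_m$ define an equivariant map
$(\mu,b)\colon X\to V_2\oplus V_\delta$, and we may take $q$ to be the
discriminant of $\mu$. The second transvectant $(\mu,b)_2$ has weight $m+2$
and takes values in $V_{\delta-2}$, so it vanishes. A point with $q\ne0$
can be moved to one where $\mu=u_1u_2$. There the vanishing means
$\partial^2b/\partial u_1\partial u_2=0$, that is,
$b=a_1u_1^\delta+a_2u_2^\delta$. At such a point the first transvectant
$(\mu,b)_1$ is a constant multiple of $a_1u_1^\delta-a_2u_2^\delta$.

Suppose that $a_1a_2=0$ at all these points. Then $(\mu,b)_1=\theta b$ for
a rational function $\theta$ whose square is a non-zero multiple of $q$. By
normality, $\theta$ is a non-zero invariant element of
$R_2=\mathfrak{sl}_2$, which is impossible. So $a_1a_2\ne0$ at some point.
Using the diagonal torus and rescaling $b$, we may assume $a_1=a_2=1$. The
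image of this point has finite stabilizer in $SL_2\times\C^*$, so the point
has a dense orbit in $X$. Thus $X$ dominates $X_m$, and $R'=\C[X_m]$ is a
graded subring of $R$.

We next estimate the size of $R'$. Let $e$, $b_0$, $b_1$ be the values of
$\mu$, $b$, $(\mu,b)_1$ at a fixed non-zero vector of $\C^2$. They are
highest weight vectors of $SL_2$-weights $2,\delta,\delta$ and degrees
$2,m,\delta$. On the open orbit, up to constant factors,
\[
e=s^2y_1y_2,\quad b_0=s^m(y_1^\delta+y_2^\delta),\quad
b_1=s^\delta(y_1^\delta-y_2^\delta),\quad q=s^4,
\]
with independent parameters $s,y_1,y_2$. So $e,b_0,q$ are algebraically
independent, and $b_1^2=qb_0^2-4e^\delta$ is not a square in $\C(e,b_0,q)$.
The monomials $e^iq^jb_0^kb_1^l$ with $l\in\{0,1\}$ are therefore linearly
independent highest weight vectors. The $SL_2$-submodule of $R'$ which they
generate has Hilbert series
\[
\frac{\partial}{\partial y}\bigg|_{y=1}
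\frac{y\,(1+t^\delta y^\delta)}{(1-t^2y^2)(1-t^4)(1-t^my^\delta)}
\ \sim\ \frac1{4m}\Big(1+\frac\delta m\Big)\frac1{(1-t)^4}
=\frac v{(1-t)^4}.
\]
The domain $R'$ has elements of the coprime degrees $2$ and $m$. It follows
that $\dim R'_j$ and $\dim R_j$ are both asymptotic to $vj^3/6$.

Suppose that $\mu$ and $b$ had a common zero $z\in Z$. For sufficiently
divisible $N$ we would have
$R'_{Nl}=(R'_N)^l\subset H^0(Z,\mathfrak m_z^l\otimes\OO(Nl))$ for all $l$.
As $\OO(N)$ is ample, the dimension of the last space grows with a strictly
smaller leading coefficient than that of $R_{Nl}$, a contradiction. So $R$
is finite over $R'$. Its rank is the ratio of the leading coefficients,
which is $1$. Since $R$ is normal, it is the normalization of $R'$.
\end{proof}

We can now state the main result, for which $S$ is no longer assumed to be
admissible.

\begin{theorem}\label{main}
Let $S$ be a compact $7$-dimensional $3$-quasi-Sasakian manifold with
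$H_1(S)=H_2(S)=0$, whose canonical foliation has generic leaf $S^3$. Then
$S$ is homothetic to a $3$-Sasakian manifold, for which exactly one of the
following holds:
\begin{description}
\item[(i)] it is isometric to $P_k$, where $k$ is the order of $H^4(S)$;
\item[(ii)] $H^4(S)$ is not cyclic, the volume is
$\operatorname{vol}(S^7)/72$, the automorphism group is finite, and the
singular set of the space of leaves is one projective plane with cone angle
$2\pi/3$ and exactly three cusps.
\end{description}
In particular, (i) holds whenever $H^4(S)$ is cyclic.
\end{theorem}
\begin{proof}
By Lemma \ref{reduction} we may assume that $S$ is $3$-Sasakian. If it is
the round sphere, it is $P_1$. Otherwise it is admissible and Theorem
\ref{config} applies. In case (B) the automorphism group is finite because
$h=0$, and $H^4(S)$ is not cyclic by Lemma \ref{sigma}. This is (ii).

In case (A), write $m=2k-1$ with $k\geq2$. The manifold $P_k$ is admissible
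and is in case (A) with the same $m$. By Lemma \ref{cone}, $S$ and $P_k$
have isomorphic graded rings. By Lemma \ref{known} they are isometric.
\end{proof}

\begin{remark}
\emph{The assumption on the generic leaf cannot be omitted. The quotient of
$S^7$ by $\mathbf I^*$, embedded diagonally in $Sp(2)$, is $3$-Sasakian,
with $H_1=H_2=0$ and $H^4=\Z_{120}$. Its generic leaf is $SO(3)$, and it is
not simply connected.}
\end{remark}

\section{Homotopy spheres and sphere bundles}

We conclude with two applications. The first shows that, in this setting,
the underlying manifold determines the metric.

\begin{corollary}
Let $S$ be a closed $2$-connected $7$-manifold with cyclic $H^4(S)$, for
instance an $S^3$-bundle over $S^4$. Then $S$ carries a $3$-Sasakian
structure with generic leaf $S^3$ if and only if it is diffeomorphic to
some $P_k$. In that case the metric is unique up to isometry.
\end{corollary}
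\begin{proof}
This follows from Theorem \ref{main}, since $k$ is the order of $H^4(S)$.
\end{proof}

In the second application we count $S^3$ and $SO(3)$ among the lens spaces.

\begin{corollary}\label{spheres}
Let $S$ be a compact $3$-quasi-Sasakian manifold with the integral homology
of $S^7$. Suppose that the generic leaf is $S^3$, or that all the leaves
are lens spaces. Then $S$ is isometric to a round sphere. In particular, no
exotic $7$-sphere carries such a structure.
\end{corollary}
\begin{proof}
By Lemma \ref{reduction} we may assume that $S$ is $3$-Sasakian. If the
generic leaf is $S^3$, then $S=P_1$ by Theorem \ref{main}. Otherwise
$SO(3)$ acts on $S$. Let $V\subset SO(3)$ be a Klein four-group. Its three
involutions are conjugate in $SO(3)$, so their fixed sets are mod $2$
homology spheres of the same dimension $a-1$. If $V$ had no fixed point,
Borel's formula \cite[Chapter XIII]{borel} would give $8=3a$, which is
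impossible. So some stabilizer in $G$ contains the quaternion group, and
the corresponding leaf is not a lens space.
\end{proof}

\end{document}
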